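\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Stationary stochastic Burgers evolutions on $\R^d$]{A necessary and sufficient condition for the existence of stationary stochastic Burgers evolutions on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

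\begin{abstract}
We determine exactly which Gaussian gradient forces, white in time and smooth and homogeneous in space, allow the stochastic Burgers equation on $\R^d$ to have a spacetime-stationary solution. In every dimension the condition is $\int_0^1\sigma(B_r)^{2/3}r^{-5/3}\,\dif r<\infty$, where $\sigma$ is the spectral measure of the force. No moment or growth assumption is made on the solutions. When the condition fails, we find the order of growth of the solution started from rest. The proof is based on a one-sided bound, at every length scale, on the second differences of the KPZ solution.
\end{abstract}
\maketitle

\section{Introduction}

We study gradient solutions of the stochastic Burgers equation
\begin{equation}\label{eq:burgers}
\dif u=\tfrac12[\Delta u-\nabla(|u|^2)]\,\dif t+\dif(\nabla V),\qquad t\ge0,\ x\in\R^d,
\end{equation}
in which the force $\nabla V$ is a centered Gaussian field with covariance
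\[
\E\,\partial_iV(t,x)\,\partial_jV(s,y)=\min\{t,s\}\int\frac{k_ik_j}{|k|^2}\cos(k\cdot(x-y))\,\sigma(\dif k).
\]
Here $\sigma$ is any nonzero finite symmetric measure on $\R^d\setminus\{0\}$ with finite moments of all positive orders, so that $V$ is smooth in space. The potential $V$ need not be stationary in space, and we normalize it by $V(t,0)=0$.

A \emph{solution} is a random field $u$ such that each $u(t,\cdot)$ is a gradient, $u$ and all of its spatial derivatives are continuous on $[0,\infty)\times\R^d$, $u(0,\cdot)$ is independent of $V$, and the time-integrated form of \eqref{eq:burgers} holds at every point. Every solution is adapted to its initial condition and the noise (Proposition~\ref{prop:FK}), and hence is a strong solution. It is \emph{space-stationary} if the law of $u(0,\cdot)$ is translation-invariant, and \emph{spacetime-stationary} if the law of $u(s+\cdot,y+\cdot)$ does not depend on $(s,y)\in[0,\infty)\times\R^d$. Writing $B_r$ for the ball of radius $r$ about the origin, we can state our main result.

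\begin{thm}\label{thm:main}
Let $d\ge1$. Equation \eqref{eq:burgers} has a spacetime-stationary solution if and only if
\begin{equation}\label{eq:test}
\int_0^1\sigma(B_r)^{2/3}\,r^{-5/3}\,\dif r<\infty.
\end{equation}
If \eqref{eq:test} holds, then for each $a\in\R^d$ there is such a solution with mean $a$, with all moments finite, and with $\sup_{t\le T,\,x\in\R^d}(1+|x|)^{-m}|u(t,x)|<\infty$ almost surely for all $m,T>0$.
\end{thm}

The quantity $\sigma(B_r)$ measures the power injected at wavenumbers below $r$. The integrand in \eqref{eq:test} is therefore the energy spectrum given by Kolmogorov's dimensional argument, and the condition asks that this spectrum carry finite energy. It is weaker than the corresponding condition $\int|k|^{-2}\sigma(\dif k)<\infty$ for the linearized equation.

We deduce Theorem~\ref{thm:main} from a quantitative statement. For $L\ge1$ define
\begin{equation}\label{eq:scales}
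R(L)=c_\sigma\int\min\{L^2,|k|^{-2}\}\,\sigma(\dif k),\quad v(L)=\Big(\frac{R(L)}{L}\Big)^{1/3},\quad\tau(L)=\frac{L}{v(L)},\quad\Theta(L)=Lv(L),
\end{equation}
where $c_\sigma$ is chosen so that $R(1)=1$. The last three quantities are the velocity, time, and height associated with the length $L$. Both $R(L)$ and $L^2/R(L)$ are nondecreasing, so $\Theta\ge1$ and
\begin{equation}\label{eq:doubling}
\lambda^{2/3}\le\tau(\lambda L)/\tau(L)\le\lambda^{4/3}\qquad(\lambda,L\ge1).
\end{equation}
For $t\ge1$ let $L(t)$ be defined by $\tau(L(t))=t$, and put
\[
\cE(t)=1+\int_1^{L(t)}v(L)^2\,\frac{\dif L}{L}.
\]
Condition \eqref{eq:test} holds exactly when $\cE$ is bounded (Lemma~\ref{lem:test}).

\begin{thm}\label{thm:rate}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] The solution with $u(0,\cdot)\equiv0$ satisfies $\E|u(t,x)|^p\le C_p\,\cE(t)^{p/2}$ for all $t\ge1$, $x\in\R^d$, and $p\ge2$.
\item[(ii)] If \eqref{eq:test} fails, then there are $c>0$ and $t_0<\infty$, depending only on $d$ and $\sigma$, such that every space-stationary solution satisfies $\PP(|u(t,x)|\ge c\,\cE(t)^{1/2})\ge c$ for all $t\ge t_0$ and $x\in\R^d$.
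\end{enumerate}
\end{thm}

For example, suppose that $\sigma(B_r)\asymp r^\alpha$ as $r\to0$. Then stationary solutions exist if and only if $\alpha>1$. For the solution started from rest, $\E|u(t,x)|^2\asymp t^{2(1-\alpha)/(2+\alpha)}$ when $0<\alpha<1$, and $\E|u(t,x)|^2\asymp\log t$ when $\alpha=1$. The case $\alpha=1$ includes the Burgers equation on the line with nonconservative noise $\partial_xV=\rho*W$, where $\dif W$ is space-time white noise and $\rho$ is a Schwartz function with $\int\rho\ne0$. That equation thus has no spacetime-stationary solution. On a finer scale, if $\sigma(B_r)\asymp r|\log r|^{-\beta}$, then stationary solutions exist if and only if $\beta>3/2$.

The result we improve is that of Dunlap \cite{Dun20}, who constructed stationary solutions for $d<4$ and $V=\rho*W$ with $\rho\in L^2(\R^d)$ smooth. Those solutions were shown to grow at most like $|x|^m$ for $m>2d/(d+4)$. For such noise $\sigma(B_r)\le Cr^2$, so \eqref{eq:test} holds with room to spare. One-dimensional problems had been treated in \cite{BCK14,BL19,DGR21}, and weak noise in $d\ge3$ in \cite{Kif97}. Recently Li \cite{Li26} studied global solutions for mollified white noise, and notes that the existence part of that work extends to all dimensions. For lattice polymers in all dimensions, see \cite{GJR23}. In all of these works the potential is itself stationary. What is new in Theorem~\ref{thm:main} is sufficiency all the way to the threshold \eqref{eq:test}, together with necessity.

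Power-law forces have a long history in physics; see for instance \cite{MHKZ89,CY95}. The closest rigorous works that we know concern minimizers with fixed boundary values. Dembin, Elboim, and Peled \cite{DEP25} found the fluctuation exponents in a fractional Brownian potential, whose Hurst index corresponds to $1-\alpha/2$ above. Otto, Palmieri, and Wagner \cite{OPW25} proved that a minimizing curve in a one-dimensional Brownian potential has logarithmically divergent energy per unit length. This is the Lagrangian counterpart of our $\log t$ law.

We prove nothing here about the uniqueness of stationary solutions or convergence to them, which are the subject of the conjectures in \cite{BK18}. Also, our nonexistence result uses stationarity in space, so it does not cover solutions that are stationary in time only.

\subsection*{Strategy of the proof and outline of the paper}
Write $u=\nabla h$, where $h$ solves the KPZ equation. From \cite{Dun20} we take the plan of combining an upper bound on the second derivatives of $h$, in the tradition of Kruzhkov (see \cite{Bor16}), with a deterministic inequality. However, the variance bound that drives \cite{DGR21,Dun20} is infinite unless $\int|k|^{-2}\sigma(\dif k)<\infty$. We replace it by proving a one-sided bound at every scale: second differences of $h$ at distance $L$ are bounded above by a quantity of order $\Theta(L)$.

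Section~\ref{sec:wp} shows that every solution is given by the Feynman--Kac formula. Section~\ref{sec:free} bounds the free energy fluctuations of a polymer whose endpoint is confined to a box. It adapts to positive temperature the shear-and-concentration argument of \cite{DEHP24}, closed self-consistently as in \cite{OPW25,DEP25}. The one-sided bound is proved in Section~\ref{sec:onesided}. A direct union bound over the boxes would cost a logarithm and miss the threshold. We avoid this by showing, from convexity and stationarity alone, that the past essentially determines the relevant box.

Section~\ref{sec:sobolev} converts one-sided bounds into a bound on $\nabla h$ in which the scales add in squares. It uses a Haar expansion in space; a Haar expansion along the minimizer appears in \cite{OPW25}. Section~\ref{sec:tight} deduces existence. Section~\ref{sec:fail} proves a matching lower bound on the variance, and the Paley--Zygmund inequality then rules out tightness.

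\subsection*{Notation}
Constants $c,C\in(0,\infty)$ depend only on $d$, $\sigma$, and their subscripts. We write $\|\cdot\|_p$ for the $L^p(\PP)$ norm, always with $2\le p<\infty$, and $\|Y\|_{p|\cG}=\E[|Y|^p\mid\cG]^{1/p}$. Expectation over auxiliary random paths is denoted by $\EE$. The standard basis of $\R^d$ is $\be_1,\dots,\be_d$, the heat kernel of $\frac12\Delta$ is $G_t$, and
\[
\delta_y^2f(x)=f(x+y)+f(x-y)-2f(x).
\]
For $0<L<1$ we set $v(L)=L$.

\section{Well-posedness}\label{sec:wp}

Let $\mu(\dif k)=|k|^{-2}\sigma(\dif k)$, and let $\mathcal H$ be the real Hilbert space of all $f\in L^2(\mu;\mathbf C)$ with $f(-k)=\overline{f(k)}$. We realize the noise as $V(t,x)=(e_x,W_t)$, where $e_x(k)=\e^{\mathrm ik\cdot x}-1$ and $W$ is now a cylindrical Wiener process on $\mathcal H$. Let $\cF_t$ be generated by $u(0,\cdot)$ and $W|_{[0,t]}$. The function $\Gamma(x)=\E V(1,x)^2=2\int(1-\cos k\cdot x)\,\mu(\dif k)$ satisfies
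\begin{equation}\label{eq:Gamma}
\Gamma(x)\le CR(L)(1+|x|^2/L^2)\quad(L\ge1),\qquad\Gamma(x)=o(|x|^2)\quad(|x|\to\infty).
\end{equation}
The second statement follows by dominated convergence.

Given $t\ge\tau>0$ and a continuous path $\gamma:[0,\tau]\to\R^d$, define
\[
H(\gamma)=-\int_{t-\tau}^tV(\dif r,\gamma_{t-r})=-\int_{t-\tau}^t(e_{\gamma_{t-r}},\dif W_r).
\]
Thus $H(\gamma)=\mathsf W(e_\gamma)$, where $e_\gamma(s)=e_{\gamma_s}$ and $\mathsf W$ is an isonormal process on $L^2([0,\tau];\mathcal H)$ independent of $\cF_{t-\tau}$. We write $\DD$ for the Malliavin derivative with respect to $\mathsf W$. Since $e_{\eta+\gamma}-e_\eta=\e^{\mathrm ik\cdot\eta}e_\gamma$, we have \emph{shear invariance}: for each fixed path $\eta$,
\begin{equation}\label{eq:shear}
\big(H(\eta+\gamma)-H(\eta)\big)_\gamma\overset{\mathrm{law}}=\big(H(\gamma)\big)_\gamma.
\end{equation}

For a solution $u$, let $h(0,\cdot)$ be the potential of $u(0,\cdot)$ that vanishes at the origin, and put
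\[
h(t,x)=h(0,x)+\frac12\int_0^t[\nabla\cdot u-|u|^2](s,x)\,\dif s+V(t,x),\qquad\phi=\e^{-h}.
\]
Then $u=\nabla h$. As in Widder's theorem for the heat equation, the positivity of $\phi$ makes growth assumptions unnecessary.

\begin{prop}\label{prop:FK}
Let $u$ be a solution. Almost surely,
\begin{equation}\label{eq:growth}
\sup_{s\le T}\int\phi(s,x)\e^{-\eps|x|^2}\,\dif x<\infty\qquad\text{for all }\eps,T>0.
\end{equation}
For $t\ge\tau>0$ and $x\in\R^d$, with $B$ a standard Brownian motion, we have almost surely
\begin{equation}\label{eq:FK}
\phi(t,x)=\EE\big[\phi(t-\tau,x+B_\tau)\,\e^{H(x+B)}\big].
\end{equation}
Moreover, a solution with $u(0,\cdot)\equiv0$ exists.
\end{prop}

In particular, $u(t,\cdot)$ is a fixed measurable function of $u(0,\cdot)$ and $V|_{[0,t]}$. Consequently, if $u$ is space-stationary, then the law of $u(t,\cdot)$ is translation-invariant for every $t$.

\begin{proof}
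The function $\chi=\e^V\phi$ is a positive classical solution of
\begin{equation}\label{eq:chi}
\partial_t\chi=\cL\chi\coloneqq\tfrac12\Delta\chi-\nabla V\cdot\nabla\chi+\tfrac12(|\nabla V|^2-\Delta V)\chi,
\end{equation}
and $\cL^*=\frac12\Delta+\nabla V\cdot\nabla+\frac12(|\nabla V|^2+\Delta V)$. The Gaussian fields $\nabla V$ and $\Delta V$ are stationary in space. So almost surely, for each $T$ there is an $A_T\ge1$ with $|\nabla V|^2+|\Delta V|\le A_T(1+|x|)$ on $[0,T]\times\R^d$.

Let $\beta(x)=(1-|x|^2)^+$. For any $A\ge0$,
\[
\tfrac12\Delta(\beta^3)-A|\nabla(\beta^3)|\ge12\beta-(12+3d+6A)\beta^2\ge-C(1+A^2)\beta^3.
\]
Given $s\le T/2$ and $y\in\R^d$, the function $\zeta(r,x)=\beta^3(x-\frac{T-r}{T-s}y)$ therefore satisfies
\[
(\partial_r+\cL^*)\zeta\ge-C\big(|y|^2/T^2+A_T(1+|y|)\big)\zeta\qquad\text{for }r\in[s,T].
\]
Testing \eqref{eq:chi} against $\zeta$ gives
\[
\int\chi(s,x)\beta^3(x-y)\,\dif x\le\e^{C|y|^2/T+CTA_T(1+|y|)}\int\chi(T,x)\beta^3(x)\,\dif x.
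\]
Since $T$ can be arbitrarily large, \eqref{eq:growth} holds for $\chi$. It then holds for $\phi$, because $V=O(|x|^{3/2})$ at infinity, locally uniformly in time.

Now put $s=t-\tau$. Let $\chi_n$ solve \eqref{eq:chi} on $(s,\infty)\times B_n$ with zero boundary values and initial condition $\eta_n\chi(s,\cdot)$. Here the $\eta_n$ are increasing smooth cutoffs, equal to $1$ on $B_{n/2}$ and vanishing near $\partial B_n$. By the maximum principle, $\chi_n$ increases to some $\tilde\chi\le\chi$. The limit solves \eqref{eq:chi} by interior estimates, and it attains the data $\chi(s,\cdot)$ continuously because $\chi_n\le\tilde\chi\le\chi$. It\^o's formula and monotone convergence give, with $\gamma=x+B$,
\[
\tilde\chi(t,x)=\EE\Big[\chi(s,\gamma_\tau)\exp\Big\{-\int_0^\tau\nabla V(t-r,\gamma_r)\cdot\dif B_r-\frac12\int_0^\tau\Delta V(t-r,\gamma_r)\,\dif r\Big\}\Big].
\]
Summing by parts in the Riemann sums for $H(\gamma)$ identifies the exponent as $H(\gamma)+V(t,x)-V(s,\gamma_\tau)$. So \eqref{eq:FK} follows once we show that $\tilde\chi=\chi$.

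Take $\zeta(r,x)=\exp\{-(1+A(r-s))(1+|x|^2)\}$. If $A$ is large in terms of $A_t$, then $(\partial_r+\cL^*)\zeta\le0$ for $s\le r\le\min\{s+1/A,t\}$. On this interval $\int(\chi-\tilde\chi)\zeta\,\dif x$ is nonincreasing; the integration by parts is justified by a cutoff and \eqref{eq:growth}. The integral is nonnegative and starts at zero, so it vanishes. Repeating the argument finitely many times, we reach time $t$.

Finally, define $\chi_n$ and $\tilde\chi$ in the same way with $s=0$ and initial condition $1$. Then $\E\tilde\chi(t,x)=\EE\exp\{\frac12\int_0^t\Gamma(B_r)\,\dif r\}$, which is finite by \eqref{eq:Gamma}. Hence $\tilde\chi$ is almost surely locally integrable. Apply interior estimates to the differences $\chi_{n'}-\chi_n$, extended locally by zero to negative times. They show that $\chi_n$ converges locally uniformly on $[0,\infty)\times\R^d$ with all spatial derivatives. Thus $u=\nabla(V-\log\tilde\chi)$ is a solution starting from zero.
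\end{proof}

\section{Free energy bound}\label{sec:free}

Fix $L\ge1$, and abbreviate $\tau=\tau(L)$, $\Theta=\Theta(L)$, and $Q=[-L/2,L/2)^d$. The definitions \eqref{eq:scales} give $\tau\Theta=L^2$ and $\tau R(L)=\Theta^2$. By \eqref{eq:Gamma}, for fixed paths $\gamma$ and $\gamma'$,
\begin{equation}\label{eq:Hvar}
\|H(\gamma)-H(\gamma')\|_2^2=\int_0^\tau\Gamma(\gamma_s-\gamma_s')\,\dif s\le\frac{C\Theta^2}{\tau}\int_0^\tau\Big(1+\frac{|\gamma_s-\gamma_s'|^2}{L^2}\Big)\dif s.
\end{equation}
Let $b$ be either a standard Brownian motion or a Brownian bridge from $0$ to $0$ on $[0,\tau]$. Let $\xi_s=(s/\tau)w+b_s$, where $w$ is any $Q$-valued random variable independent of $b$. Define
\[
F=\log\EE\,\e^{H(\xi)},\qquad\langle\,\cdot\,\rangle=\e^{-F}\EE[\,\cdot\ \e^{H(\xi)}].
\]
The second part of \eqref{eq:Gamma} shows that, uniformly in the law of $w$,
\begin{equation}\label{eq:apriori}
\E\EE\,\e^{qH(\xi)}\le C_{q,L}\qquad\text{for all }q\in\R.
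\end{equation}
Hence $\e^F$ has all positive and negative moments, and $F$ is Malliavin differentiable in every $L^p$, with $\DD F=\langle e_\xi\rangle$.

\begin{prop}\label{prop:free}
Uniformly in $L$ and in the law of $w$, we have
\[
\|F-\E F\|_p\le C_p\Theta,\qquad\big\|\langle|b_s|^2\rangle^{1/2}\big\|_p\le C_pL\sqrt{s/\tau}\quad(0\le s\le\tau).
\]
\end{prop}

\begin{proof}
Let $X=\|F-\E F\|_p<\infty$ and $Y_s=\|\langle|b_s|^2\rangle^{1/2}\|_p$. We use the Gaussian inequality $\|F-\E F\|_p\le C_p\||\DD F|\|_p$ of Maurey and Pisier \cite{Pis86}. Since $|\DD F|^2\le\int_0^\tau\langle\Gamma(\xi_s)\rangle\,\dif s$, it gives, by \eqref{eq:Hvar},
\begin{equation}\label{eq:XY}
X\le C_p\Theta\big(1+L^{-1}\sup_sY_s\big).
\end{equation}

For the reverse bound, let $K(r,s)\in[0,s]$ be the covariance of a coordinate of $b$. Fix $s$ and $\theta\in\R^d$, and let $\eta_r=K(r,s)\theta$. The Cameron--Martin formula gives
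\[
\log\langle\e^{\theta\cdot b_s}\rangle=\tfrac12|\theta|^2K(s,s)+H(\eta)+F'-F,\qquad F'=\log\EE\,\e^{H(\eta+\xi)-H(\eta)}.
\]
By \eqref{eq:shear}, $F'$ has the law of $F$. So the left side has $L^p$ norm at most $|\theta|^2s+C_p\Theta(1+|\theta|s/L)+2X$. Since $(1+\log x)^2$ is concave on $[1,\infty)$, we have $\langle U^2\rangle^{1/2}\le1+\log\langle\e^U\rangle$ for $U\ge0$. Applying this to $U=\lambda|b_s\cdot\be_i|$, and taking $\theta=\pm\lambda\be_i$ above, we obtain
\begin{equation}\label{eq:YX}
Y_s\le C_p\Big(\frac{\Theta+X}{\lambda}+\lambda s+\frac{\Theta s}{L}\Big)\qquad\text{for all }\lambda>0.
\end{equation}
Here we used $\Theta\ge1$.

Take $\lambda=A\Theta/L$ with $A\ge1$. Then \eqref{eq:XY} and \eqref{eq:YX} yield $X\le C_p(A\Theta+X/A)$, and choosing $A$ large proves the first claim. The second is \eqref{eq:YX} with $\lambda=\sqrt{\Theta/s}$.
\end{proof}

\section{A Kruzhkov-type estimate at every scale}\label{sec:onesided}

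In this section $u$ is an arbitrary space-stationary solution and $t\ge1$. No constant depends on $u$ or $t$. Our aim is the following bound.

\begin{prop}\label{prop:onesided}
If $x\in\R^d$ and $0<|y|\le L(t)$, then $\|(\delta_y^2h(t,x))^+\|_p\le C_p|y|\,v(|y|)$.
\end{prop}

\subsection{Decomposition into boxes}
Fix $L\in[1,L(t)]$, let $\tau,\Theta,Q$ be as in Section~\ref{sec:free}, and put $\cG=\cF_{t-\tau}$ and $\phi_0=\phi(t-\tau,\cdot)$. Let $\ell_{x,w}(s)=(1-s/\tau)x+(s/\tau)w$, and let $b$ be a Brownian bridge. By \eqref{eq:FK},
\[
\phi(t,x)=\sum_{z\in L\Z^d}Z_z(x),\qquad Z_z(x)=\int_{z+Q}\phi_0(w)G_\tau(x-w)\,\EE\,\e^{H(\ell_{x,w}+b)}\,\dif w.
\]
Put $\pi_x(z)=Z_z(x)/\phi(t,x)$. We write $\langle\cdot\rangle_{x,z}$ for the Gibbs average, with partition function $Z_z(x)$, over the path $\gamma=\ell_{x,w}+b$.

The field $H$ is independent of $\cG$, and $\ell_{x,w}=\ell_{x,z}+\ell_{0,w-z}$. So \eqref{eq:shear} and Proposition~\ref{prop:free} give
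\begin{equation}\label{eq:decomp}
\log Z_z(x)=\psi_z(x)-\frac{|x|^2}{2\tau}+H(\ell_{x,z})+X_z(x),\qquad\|X_z(x)\|_{p|\cG}\le C_p\Theta,
\end{equation}
where
\[
\psi_z(x)=\frac{|x|^2}{2\tau}+\E[\log Z_z(x)\mid\cG]=\E\Big[\log\int_{z+Q}\e^{x\cdot w/\tau}\phi_0(w)G_\tau(w)\,\EE\,\e^{H(\ell_{0,w-z}+b)}\,\dif w\Bigm|\cG\Big].
\]
In the last expression $x$ enters only through $\e^{x\cdot w/\tau}$. Hence $\psi_z$ is convex, and
\begin{equation}\label{eq:slope}
|\psi_z(x)-\psi_z(0)-x\cdot z/\tau|\le L|x|_{\ell^1}/(2\tau).
\end{equation}

By \eqref{eq:growth} and \eqref{eq:apriori}, $\psi_z(x)\to-\infty$ as $|z|\to\infty$. Thus $\psi=\max_z\psi_z$ is a finite convex function. Choose a $\cG$-measurable $z_*$ with $\psi_{z_*}(0)=\psi(0)$, and define
\[
N_z=\frac{|z-z_*|_{\ell^\infty}}{L},\qquad M=1+\frac1\Theta\sum_{i=1}^d\sum_{j=1}^\infty j^{-4}\,\delta^2_{jL\be_i}\psi(0).
\]

\begin{lem}\label{lem:M}
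We have $\E M\le C$, and for all $z\in L\Z^d$,
\begin{equation}\label{eq:penalty}
\psi_z(0)-\psi_{z_*}(0)\le\Theta\big(N_z-cM^{-1/3}N_z^{4/3}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $g(x)=\psi(x)-|x|^2/(2\tau)=\max_z\E[\log Z_z(x)\mid\cG]$. Translating $\phi_0$ by an element of $L\Z^d$ translates $g$, and multiplying $\phi_0$ by a constant adds a constant to $g$. Since $\nabla\log\phi_0$ is stationary, for $y\in L\Z^d$ the variables $U=g(y)-g(0)$ and $U'=g(0)-g(-y)$ have the same law. Also,
\[
U-U'=\delta_y^2\psi(0)-|y|^2/\tau\ge-|y|^2/\tau.
\]
Let $T_n(r)=\max\{-n,\min\{r,n\}\}$. The variable $T_n(U)-T_n(U')$ has mean zero, and its positive and negative parts increase to those of $U-U'$. Hence $\E(U-U')=0$, even if $U$ is not integrable. Thus $\E\,\delta_{jL\be_i}^2\psi(0)=j^2\Theta$, and $\E M\le C$.

Given $z$ and $j\ge1$, choose $y=\pm jL\be_i$ with $y\cdot(z-z_*)=jL^2N_z$. By \eqref{eq:slope},
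\[
Mj^4\Theta\ge\delta_y^2\psi(0)\ge\psi_z(y)+\psi_{z_*}(-y)-2\psi_{z_*}(0)\ge\psi_z(0)-\psi_{z_*}(0)+\Theta(jN_z-j).
\]
So $\psi_z(0)-\psi_{z_*}(0)\le\Theta(2Mj^4-jN_z)$, and this also holds for $j=0$. Now take $j=\lfloor(N_z/(4M))^{1/3}\rfloor$.
\end{proof}

From now on $\Xi\ge1$ denotes a random variable, changing from line to line, with $\|\Xi\|_{p|\cG}\le C_p$ for all $p$. It may depend on fixed parameters such as $x$, but not on $z$. We repeatedly use the following union bound:
\begin{equation}\label{eq:union}
\text{if }\|Y_z\|_{p|\cG}\le C_p\text{ for all }p\text{ and }z,\quad\text{then}\quad|Y_z|\le\Xi(1+N_z)^\eps\text{ for all }z.
\end{equation}
Here $\eps>0$ is arbitrary, and the bounds on $\Xi$ depend on it. To prove \eqref{eq:union}, sum $|Y_z|^p(1+N_z)^{-p\eps}$ over $z$ with $p\eps>d$, recalling that $z_*$ is $\cG$-measurable.

\begin{lem}\label{lem:local}
For each $x\in B_{4L}$ we have
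\begin{equation}\label{eq:local}
\sum_z\pi_x(z)(1+N_z)\le M^2\Xi,
\end{equation}
and, with $a=-z_*/\tau$,
\begin{equation}\label{eq:affine}
\|h(t,x)-h(t,0)-a\cdot x\|_{p|\cG}\le C_pM^2\Theta.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Hvar}, $\|H(\ell_{x,z})-H(\ell_{x,z_*})\|_{p|\cG}\le C_p\Theta(1+N_z)$. Combining this with \eqref{eq:decomp}--\eqref{eq:union}, we get
\begin{equation}\label{eq:ratio}
\log\frac{Z_z(x)}{Z_{z_*}(x)}\le\Theta\big(\Xi(1+N_z)^{7/6}-cM^{-1/3}N_z^{4/3}\big).
\end{equation}
The right side is at most $-N_z$ once $N_z\ge CM^2\Xi^6$. This proves \eqref{eq:local}.

Next, $\|H(\ell_{x,z})-H(\ell_{0,z})\|_{p|\cG}\le C_p\Theta$. So \eqref{eq:decomp}, \eqref{eq:slope}, and \eqref{eq:union} give
\[
\big|\log(Z_z(x)/Z_z(0))+a\cdot x\big|\le\Theta\,\Xi(1+N_z).
\]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\sum_z\pi_0(z)\log\frac{Z_z(x)}{Z_z(0)}\le h(t,0)-h(t,x)\le\sum_z\pi_x(z)\log\frac{Z_z(x)}{Z_z(0)}.
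\end{equation}
Now \eqref{eq:affine} follows from \eqref{eq:local}, applied at $0$ and at $x$.
\end{proof}

\subsection{The one-sided bound}
\begin{proof}[Proof of Proposition~\ref{prop:onesided}]
By stationarity we may take $x=0$. Let $L=\max\{|y|,1\}$. We claim that for all $p$ and $z$,
\begin{equation}\label{eq:boxwise}
\big\|(-\delta_y^2\log Z_z(0))^+\big\|_{p|\cG}\le C_p|y|\,v(|y|).
\end{equation}
If $|y|\ge1$, this follows from \eqref{eq:decomp}, the convexity of $\psi_z$, and \eqref{eq:Hvar}, since $|y|^2/\tau=\Theta=|y|v(|y|)$.

If $|y|<1$, then $L=\tau=1$. We have $G_1(y-w)G_1(-y-w)=\e^{-|y|^2}G_1(w)^2$, so the Cauchy--Schwarz and Jensen inequalities give
\[
-\delta_y^2\log Z_z(0)\le|y|^2-\langle Y\rangle_{0,z},\qquad Y(\gamma)=H(\gamma+\ell_{y,0})+H(\gamma-\ell_{y,0})-2H(\gamma).
\]
For each fixed $\gamma$, the variable $Y(\gamma)$ is centered Gaussian with variance at most $|y|^4\int|k|^2\sigma(\dif k)$. Put $\tilde H=H(\gamma)-H(\ell_{0,z})$, and let $\EE$ average over $b$ and over $w\in z+Q$ with density proportional to $\phi_0G_1$. Then $\langle|Y|\rangle_{0,z}\le\EE[|Y|\e^{\tilde H}]\,\EE[\e^{-\tilde H}]$. H\"older's inequality, \eqref{eq:shear}, and \eqref{eq:apriori} with $L=1$ now give \eqref{eq:boxwise}.

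Add the first inequality in \eqref{eq:jensen} at $x=y$ and at $x=-y$. Using \eqref{eq:boxwise}, then \eqref{eq:union} with $\eps=1/(2p)$, and finally concavity and \eqref{eq:local}, we find that
\[
\delta_y^2h(t,0)\le-\sum_z\pi_0(z)\,\delta_y^2\log Z_z(0)\le|y|v(|y|)\,\Xi\sum_z\pi_0(z)(1+N_z)^{1/(2p)}\le|y|v(|y|)\,\Xi\,M^{1/p}.
\]
Since $M$ is $\cG$-measurable, $\E[\Xi^pM]\le C_p\E M\le C_p$.
\end{proof}

\section{The square-function inequality}\label{sec:sobolev}

This section is deterministic. Fix $p\ge2$ and $L>0$, and put $L_n=2^{-n}L$ and $J=[-4L,4L]$. For an interval $I$, write $\|g\|_I=(L^{-1}\int_I|g|^p)^{1/p}$. Given $f\in\mathcal C^1(\R)$, let $D_n=L_n^{-1}\delta^2_{L_n}f$.

\begin{prop}\label{prop:sobolev}
We have
\begin{equation}\label{eq:sobolev}
\|f'\|_{[0,L]}\le C_p\Big[L^{-1}\|f\|_J+\Big(\sum_{n\ge1}\|D_n^+\|_J^2\Big)^{1/2}\Big].
\end{equation}
\end{prop}

The reason that positive parts suffice is the following lemma.

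\begin{lem}\label{lem:twosided}
The quantity $(\sum_{n\ge1}\|D_n\|^2_{[-2L,2L]})^{1/2}$ is bounded by the right side of \eqref{eq:sobolev}.
\end{lem}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:sobolev}]
For $\theta\in[-L,L]$, the averages of $f'$ over the dyadic subintervals of $[\theta,\theta+L]$ form a martingale converging to $f'$. It starts at $(f(\theta+L)-f(\theta))/L$. Let $P_n$ be the set of the $2^{n-1}$ odd multiples of $L_n$ in $[0,L]$. For $r\in P_n$, the $n$th increment equals $\pm\frac12D_n(\theta+r)$ on the two halves of the interval of length $L_{n-1}$ centered at $\theta+r$. Burkholder's inequality \cite{Bur66} bounds the $L^p$ norm of a martingale by $C_p$ times that of its square function. Together with Minkowski's inequality, it gives
\[
\|f'\|_{[\theta,\theta+L]}\le\frac{|f(\theta+L)-f(\theta)|}{L}+C_p\Big(\sum_{n\ge1}\Big(2^{1-n}\sum_{r\in P_n}|D_n(\theta+r)|^p\Big)^{2/p}\Big)^{1/2}.
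\]
Take the norm $\|\cdot\|_{[-L,L]}$ in $\theta$. The left side becomes at least $\|f'\|_{[0,L]}$. By Minkowski's inequality again, the right side becomes at most $2L^{-1}\|f\|_J+C_p(\sum_{n\ge1}\|D_n\|_{[-2L,2L]}^2)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twosided}]
For $n\ge1$ we have the identity
\[
D_{n-1}(r)=\tfrac12D_n(r-L_n)+D_n(r)+\tfrac12D_n(r+L_n).
\]
Since $|D_n|=2D_n^+-D_n$, it follows that
\[
\tfrac12|D_n(r-L_n)|+|D_n(r)|+\tfrac12|D_n(r+L_n)|\le|D_{n-1}(r)|+D_n^+(r-L_n)+2D_n^+(r)+D_n^+(r+L_n).
\]
Let $J_n=[-2L-L_n,2L+L_n]$, so that $J_n\subset J_{n-1}\pm L_n\subset J$. Take the norm over $r\in J_{n-1}$. The $p$th power of the left side is at least the sum of the $p$th powers of its three terms, so
\[
(1+2^{1-p})^{1/p}\|D_n\|_{J_n}\le\|D_{n-1}\|_{J_{n-1}}+4\|D_n^+\|_J.
\]
With $\kappa=(1+2^{1-p})^{-1/p}<1$, iteration gives
\[
\|D_n\|_{J_n}\le\kappa^n\|D_0\|_{J_0}+4\sum_{j=1}^n\kappa^{n-j+1}\|D_j^+\|_J.
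\]
Since $\|D_0\|_{J_0}\le4L^{-1}\|f\|_J$, Young's convolution inequality in $\ell^2$ completes the proof.
\end{proof}

\section{Proof of tightness}\label{sec:tight}

\subsection{Moment bounds}
We combine the last two sections in a form that serves both halves of Theorem~\ref{thm:rate}.

\begin{lem}\label{lem:moment}
Let $u$ be a space-stationary solution, $t\ge1$, and $L=L(t)$. Suppose that an event $E$, a random vector $a$, and a constant $K\ge1$ satisfy
\[
\|\mathbf 1_E(h(t,x)-h(t,0)-a\cdot x)\|_p\le K\Theta(L)\qquad\text{for all }x\in B_{4L}.
\]
Then for each $i\in\{1,\dots,d\}$,
\[
\frac1L\int_0^L\E\big[\mathbf 1_E|u_i(t,r\be_i)-a_i|^p\big]\,\dif r\le C_pK^p\,\cE(t)^{p/2}.
\]
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:sobolev} to $f(r)=\mathbf 1_E(h(t,r\be_i)-h(t,0)-a_ir)$, and take $L^p(\PP)$ norms. By Minkowski's inequality and Proposition~\ref{prop:onesided}, the result is at most
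\[
C_pKv(L)+C_p\Big(\sum_{n\ge1}v(L_n)^2\Big)^{1/2}.
\]
By \eqref{eq:doubling}, $v$ changes by at most a bounded factor on each $[L_{n+1},L_n]$. Hence $\sum_{n\ge0}v(L_n)^2\le C\int_0^Lv(r)^2\,\dif r/r\le C\cE(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(i)]
Let $L=L(t)$, so that $\tau=t$. Regarding $x$ as a constant path, \eqref{eq:FK} gives
\[
-h(t,x)=H(x)+F_x,\qquad F_x=\log\EE\,\e^{H(x+B)-H(x)}.
\]
By \eqref{eq:shear}, the law of $F_x$ does not depend on $x$. Apply Proposition~\ref{prop:free} with $b=B$ and $w=0$. Together with \eqref{eq:Hvar}, it shows that $\|h(t,x)-h(t,0)\|_p\le C_p\Theta(L)$ for $x\in B_{4L}$. Now use Lemma~\ref{lem:moment}, with $a=0$ and $E$ the whole probability space, and the stationarity of $u(t,\cdot)$.
\end{proof}

This proof also shows that $\E h(t,x)$ does not depend on $x$. The solution started from zero therefore has mean zero.

\subsection{Stationary solutions}
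\begin{lem}\label{lem:test}
The function $\cE$ is bounded if and only if \eqref{eq:test} holds.
\end{lem}

\begin{proof}
By \eqref{eq:scales}, for $L\ge1$,
\[
cL\sigma(B_{1/L})\le v(L)^3\le C\sum_{j\ge0}4^{-j}L\sigma(B_{2^j/L}).
\]
Raise this to the power $2/3$, which is subadditive, and substitute $r=2^j/L$ in the $j$th term. We get
\[
c\int_0^1\sigma(B_r)^{2/3}r^{-5/3}\,\dif r\le\int_1^\infty v(L)^2\frac{\dif L}L\le C\sum_{j\ge0}2^{-2j/3}\int_0^\infty\sigma(B_r)^{2/3}r^{-5/3}\,\dif r.
\]
The last integral converges at infinity because $\sigma$ is finite.
\end{proof}

\begin{proof}[Proof of existence in Theorem~\ref{thm:main}]
Assume \eqref{eq:test}, and let $u$ be the solution started from zero. By Theorem~\ref{thm:rate}(i) and Lemma~\ref{lem:test}, $\sup_{t\ge1,\,x}\|u(t,x)\|_p<\infty$ for every $p$. For $T\ge1$ put $u^T=u(T+\cdot,\cdot)$ and $V^T=V(T+\cdot,\cdot)-V(T,\cdot)$. Then $w=u^T-\nabla V^T$ solves
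\[
\partial_tw-\tfrac12\Delta w=\tfrac12\nabla(\Delta V^T-|u^T|^2).
\]
For $p>d+2$, interior estimates for the heat equation \cite{LSU68} bound a H\"older norm of $w$ on a compact cylinder by a constant times the $L^p$ norms of $w$ and $\Delta V^T-|u^T|^2$ on a larger one. Hence the supremum of $|u|$ over a unit cylinder in $\{t\ge2\}$ has all moments, uniformly in the cylinder. Iterating the interior Schauder estimates shows that a local H\"older norm of each spatial derivative of $u$ is bounded in probability, uniformly over unit cylinders in $\{t\ge3\}$. So the laws of $(u^T,V^T)$, $T\ge3$, are tight in the Polish space $\mathcal C([0,\infty);\mathcal C^\infty(\R^d;\R^{d+1}))$, with the topology of locally uniform convergence of all spatial derivatives.

We now run the Krylov--Bogoliubov argument on this path space. Average these laws over $T\in[3,3+n]$, and let $(u^*,V^*)$ be distributed according to a subsequential limit as $n\to\infty$. The integrated equation and the gradient property are closed conditions. The law of the noise, its independence from the initial condition, and invariance under spatial translations all pass to the limit. A time shift by $s$ is continuous on path space and changes the averaged law by at most $2s/n$ in total variation. Thus $u^*$ is a spacetime-stationary solution.

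The local suprema of $|u^*|$ have all moments by Fatou's lemma, and the growth bound follows from the Borel--Cantelli lemma. Uniform integrability gives $\E u^*=0$. Finally, $u^*(t,x-at)+a$ is spacetime-stationary with mean $a$. It solves \eqref{eq:burgers} with the potential $\int_0^t[V^*(\dif r,x-ar)-V^*(\dif r,-ar)]$, which has the law of $V$.
\end{proof}

\section{Failure of tightness}\label{sec:fail}

Throughout this section $u$ is a space-stationary solution. Let $\sigma_i$ be the restriction of $\sigma$ to the cone $\{k:|k_i|=|k|_{\ell^\infty}\}$. We first show that the forcing at each scale makes a definite contribution to the variance of $h$.

\begin{lem}\label{lem:var}
Let $1\le L\le L(t)$, and let $\tau$, $\cG$, and $M$ be as in Section~\ref{sec:onesided}. For each $i$,
\begin{align*}
\Var\big(L^{-1}(h(t,L\be_i)-h(t,0))\bigm|\cG\big)&\ge cM^{-4}\tau\,\sigma_i(\{|k|\le1/L\}),\\
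\Var\big(L^{-1}\delta^2_{L\be_i}h(t,0)\bigm|\cG\big)&\ge cM^{-4}\tau\,\sigma_i(\{1/(2L)<|k|\le1/L\}).
\end{align*}
\end{lem}

\begin{proof}
We work conditionally on $\cG$, with $x\in\{0,\pm L\be_i\}$. Put $\langle\cdot\rangle_x=\sum_z\pi_x(z)\langle\cdot\rangle_{x,z}$. Then $h(t,x)$ is Malliavin differentiable in $L^2$, with $\DD h(t,x)=-\langle e_\gamma\rangle_x$. To see this, first restrict the sum defining $\phi(t,x)$ to $N_z\le n$, in which case the formula follows from \eqref{eq:apriori}. Proposition~\ref{prop:free}, \eqref{eq:Hvar}, and \eqref{eq:union} give $|\langle e_\gamma\rangle_{x,z}-e_{\ell_{x,z_*}}|\le\Theta\,\Xi(1+N_z)$. This bound and \eqref{eq:ratio} dominate the truncated free energies and their derivatives in $L^2$, uniformly in $n$, so we may let $n\to\infty$.

Let $g_x(s,k)=\E[\langle\e^{\mathrm ik\cdot\gamma_s}\rangle_x\mid\cG]$. The variance of a Malliavin differentiable variable $U$ is at least that of its projection on the first Wiener chaos, which is $|\E\,\DD U|^2$. So if $U=\sum_xc_xh(t,x)$ with $\sum_xc_x=0$, then
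\begin{equation}\label{eq:chaos}
\Var(U\mid\cG)\ge\int_0^\tau\!\!\int\Big|\sum_xc_xg_x(s,k)\Big|^2\mu(\dif k)\,\dif s.
\end{equation}
We have $\gamma_s-x-(s/\tau)z_*=(s/\tau)(w-z_*-x)+b_s$. By Proposition~\ref{prop:free} and \eqref{eq:union},
\[
\langle|\gamma_s-x-(s/\tau)z_*|\rangle_{x,z}\le L\sqrt{s/\tau}\;\Xi(1+N_z).
\]
Therefore, by \eqref{eq:local},
\begin{equation}\label{eq:gx}
\big|g_x(s,k)-\e^{\mathrm ik\cdot(x+(s/\tau)z_*)}\big|\le CM^2|k|L\sqrt{s/\tau}.
\end{equation}

Suppose that $|k_i|=|k|_{\ell^\infty}$ and $|k|L\le1$. Then $|\e^{\mathrm ik_iL}-1|\ge c|k|L$. If also $|k|L>1/2$, then $2-2\cos(k_iL)\ge c|k|L$. In each of the two cases of the lemma, \eqref{eq:gx} thus shows that $|\sum_xc_xg_x(s,k)|\ge c|k|L$ for all $s\le c\tau M^{-4}$ and all $k$ in the stated range. Insert this into \eqref{eq:chaos}, and recall that $|k|^2\mu=\sigma$.
\end{proof}

Next we check that these contributions add up to $\cE(t)$. Let $L=L(t)$ and $L_n=2^{-n}L$, and let $m$ be the largest integer with $L_m\ge1$. Define
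\[
S_0=\{|k|\le1/L\},\qquad S_n=\{1/(2L_n)<|k|\le1/L_n\}\quad(1\le n\le m).
\]

\begin{lem}\label{lem:sum}
For some $i$ we have $\sum_{n=0}^m\tau(L_n)\sigma_i(S_n)\ge c\,\cE(t)-C$.
\end{lem}

\begin{proof}
Since $v(r)^2=\tau(r)R(r)/r^2$ for $r\ge1$,
\[
\cE(t)-1=c_\sigma\int\!\!\int_1^L\tau(r)\min\{1,(|k|r)^{-2}\}\,\frac{\dif r}r\,\sigma(\dif k).
\]
Let $r_k$ be the point of $[1,L]$ nearest to $1/|k|$. By \eqref{eq:doubling}, for $r\in[1,L]$,
\[
\tau(r)\min\{1,(|k|r)^{-2}\}\le\tau(r_k)\min\{r/r_k,\,r_k/r\}^{2/3}.
\]
So the inner integral is at most $3\tau(r_k)$. We have $r_k\le2L_n$ on $S_n$, and $r_k\le2$ outside $S_0\cup\dots\cup S_m$. Hence $\cE(t)\le C+C\sum_{n=0}^m\tau(L_n)\sigma(S_n)$, and it remains to note that $\sigma\le\sum_i\sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(ii)]
By Lemma~\ref{lem:M}, there is a constant $K$ such that $\PP(M>K)\le1/4$ for every space-stationary solution and every scale. Let $M_0$ and $a$ be the variables of Lemma~\ref{lem:local} at the scale $L=L(t)$, for which $\cG=\cF_0$. Set $E=\{M_0\le K\}\in\cF_0$.

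Let $u'$ be the solution with the same initial condition as $u$ and an independent copy of the noise. Take $i$ from Lemma~\ref{lem:sum}, let $\varrho$ be uniform on $[0,L]$ and independent of everything else, and define
\[
X=\mathbf 1_E\,|u_i(t,\varrho\be_i)-u_i'(t,\varrho\be_i)|.
\]
The two solutions share $a$ and $E$. So \eqref{eq:affine} and Lemma~\ref{lem:moment} give
\begin{equation}\label{eq:fourth}
\E X^4\le C\cE(t)^2.
\end{equation}

To bound $\E X^2$ from below, expand $r\mapsto(u_i-u_i')(t,r\be_i)$ in the Haar basis of $[0,L]$, as in the proof of Proposition~\ref{prop:sobolev}. Given $\cF_0$, the fields $u$ and $u'$ are independent and identically distributed. Bessel's inequality therefore yields
\begin{multline*}
\E X^2\ge2\,\E\Big[\mathbf 1_E\Var\big(L^{-1}(h(t,L\be_i)-h(t,0))\bigm|\cF_0\big)\Big]\\
+\frac12\sum_{n=1}^m2^{1-n}\sum_{r\in P_n}\E\Big[\mathbf 1_E\Var\big(L_n^{-1}\delta^2_{L_n\be_i}h(t,r\be_i)\bigm|\cF_0\big)\Big].
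\end{multline*}
By the law of total variance, the term indexed by $(n,r)$ can only decrease if we replace $\cF_0$ by $\cF_{t-\tau(L_n)}$. We then apply Lemma~\ref{lem:var}, at the scale $L_n$, to the solution translated by $r\be_i$. The corresponding variable $M$ satisfies $\PP(E\cap\{M\le K\})\ge1/2$, so $\E[\mathbf 1_EM^{-4}]\ge c$. The first term is handled by the first bound of Lemma~\ref{lem:var}. With Lemma~\ref{lem:sum}, we conclude that
\begin{equation}\label{eq:second}
\E X^2\ge c\sum_{n=0}^m\tau(L_n)\sigma_i(S_n)\ge c\,\cE(t)-C.
\end{equation}

If \eqref{eq:test} fails, then $\cE(t)\to\infty$ by Lemma~\ref{lem:test}. For $t\ge t_0(d,\sigma)$, the bounds \eqref{eq:fourth} and \eqref{eq:second} and the Paley--Zygmund inequality give $\PP(X\ge c\,\cE(t)^{1/2})\ge c$. On the other hand, $u(t,\varrho\be_i)$ and $u'(t,\varrho\be_i)$ both have the law of $u(t,x)$. Hence $\PP(X\ge2\lambda)\le2\,\PP(|u(t,x)|\ge\lambda)$ for every $\lambda>0$, and the claim follows.
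\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
If $u$ is spacetime-stationary, then the law of $u(t,0)$ does not depend on $t$. Were \eqref{eq:test} to fail, we would have $\cE(t)\to\infty$, and hence $\PP(|u(t,0)|\ge c\,\cE(t)^{1/2})\to0$. This contradicts Theorem~\ref{thm:rate}(ii).
\end{proof}

\end{document}
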